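\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Poinc}{\mathrm{Poinc}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
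\newcommand{\cZ}{\mathcal Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Fourier dual of the Harder-Narasimhan stratification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a smooth projective curve in any characteristic and let $G$ be a connected reductive group. Non-reductive GIT gives moduli spaces of unstable $G$-bundles on $C$ only after the Harder-Narasimhan strata are cut into loci where unipotent automorphism groups have constant dimension.

We show that after Fourier transform all strata can be treated together, with no condition on automorphisms. Finitely many wall-crossings lead from the Harder-Narasimhan stratification to a decomposition indexed by semistable systems of Hodge bundles. The associated Poincar\'e series functors are fully faithful and form a semiorthogonal decomposition of sheaves on $\Bun_G$. Over a finite field they give an orthogonal decomposition of unramified automorphic functions.

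For vector bundles of coprime rank and degree, the functions with no destabilising constant term acquire an explicit orthogonal basis. It is indexed by the rational points of a smooth projective variety, the $\mathbb G_m$-fixed locus in the moduli space of stable Higgs bundles.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix an algebraically closed field $\Bbbk$ of any characteristic, and a connected smooth projective curve $C$ over $\Bbbk$ of genus $g$ with canonical bundle $\omega$. Let $G$ be a connected reductive group with maximal torus and Borel subgroup $T\subseteq B$. Choose a rational Weyl invariant inner product on $\fa:=X_*(T)\otimes\mathbb R$, the standard one if $G=\GL_r$, and use it to view characters as vectors in $\fa$. A dominant $\lambda\in\fa$ gives a parabolic subgroup $P=P_\lambda=L\ltimes U$ and a grading $\fg=\bigoplus_{a\in\mathbb R}\fg_a$. The \emph{degree} of a $P$-bundle or $L$-bundle $F$ is the vector $\deg F\in\fa_L:=X^*(L)\otimes\mathbb R$ with $\ip{\chi}{\deg F}=\deg F(\chi)$ for all characters $\chi$ of $L$.

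Jackson \cite{Jac} and Qiao \cite{Qiao} constructed moduli spaces of unstable sheaves with two stable Harder-Narasimhan subquotients $E_1,E_2$ and a fixed value of $\dim\Hom(E_2,E_1)$. The extensions to higher length and to principal bundles \cite{HJ,Mod,CM} also require unipotent stabilisers not to jump. The reason is already visible in length 2. The spaces $\Ext^1(E_2,E_1)$ are cokernels of varying dimension, so their spaces of lines do not form a projective family. The dual spaces $\Hom(E_1,E_2\otimes\omega)$ are kernels, and their spaces of lines do. We show that this duality is the first step of a finite process which applies to the whole of $\Bun_G$.

Let $t>0$. Write $N^+\subseteq N\subseteq U$ for the subgroups generated by the root groups with $\ip\alpha\lambda>t$ and $\ip\alpha\lambda\geq t$ respectively, so that $V:=N/N^+\cong\fg_t$. A \emph{$t$-pair of weight $\lambda$} is an $L$-bundle $F$ with a homomorphism $\phi:F(V)\to\omega$. There is a notion of semistability for such pairs (Definition \ref{def:ss}). We use the following notation:
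\begin{itemize}
\item $\tau=(\lambda,d)$ is a \emph{$t$-type} if the stack $\cZ^\sst_\tau$ of semistable $t$-pairs of weight $\lambda$ and degree $d$ is non-empty;
\item $\Phi(\lambda,d):=\ip\lambda d-\frac12|\lambda|^2$;
\item $\cY^\sst_\tau:=\cZ^\sst_\tau\times_{\Bun_L}\Bun_{P/N}$.
\end{itemize}
For $G=\GL_r$, a $t$-pair is an $\mathbb R$-graded vector bundle with maps $E_a\to E_{a-t}\otimes\omega$.

For a stack $X$, let $D(X)$ denote the derived category of constructible $\overline{\mathbb Q}_\ell$-sheaves if $\mathrm{char}\,\Bbbk>0$, and of holonomic $D$-modules if $\mathrm{char}\,\Bbbk=0$. Complexes are bounded on quasi-compact opens. Let $D_!(X)$ consist of the extensions by zero from quasi-compact opens. Extension by zero, Fourier transform, pullback and $!$-pushforward define a \emph{Poincar\'e series functor}
\begin{equation}
\Poinc_\tau:D_\psi(\cY^\sst_\tau)\to D(\Bun^d_{P/N^+})\to D(\Bun_P^d)\to D(\Bun_G),
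\end{equation}
where $\psi$ indicates a twist by a $\mathbb G_a$-torsor. Over $\Fq$, the source is replaced by finite dimensional spaces $\Theta(z)$ of theta functions attached to the points $z\in\cZ^\sst_\tau(\Fq)$. When $N=U$ we have $\cY_\tau^\sst=\cZ_\tau^\sst$, there is no twist, and $\dim\Theta(z)=1$. We prove the following.

\begin{theorem*}
Let $t>0$ be rational.
\begin{itemize}
\item[(1)] The functors $\Poinc_\tau$, for $t$-types $\tau$, are fully faithful, and their images generate the triangulated category $D_!(\Bun_G)$. If $\tau\ne\tau'$ and $\Phi(\tau)\geq\Phi(\tau')$, then $\RHom(\Poinc_{\tau'}(-),\Poinc_\tau(-))=0$.
\item[(2)] If $C$ is defined over $\Fq$ and $G$ is split, Poincar\'e series give a unitary isomorphism onto the finitely supported functions
\begin{equation}
\bigoplus_\tau\ \bigoplus_{z\in\cZ^\sst_\tau(\Fq)/\cong}\Theta(z)^{\Aut(z)}\ \cong\ \Fun_c(\Bun_G(\Fq)).
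\end{equation}
\item[(3)] For $t\gg0$ these are the decompositions by Harder-Narasimhan strata. For $0<t\ll1$ the summands do not depend on $t$, and every semistable $t$-pair defines a semistable Higgs bundle for a Levi subgroup, fixed by scaling. In each degree, finitely many types have this Levi subgroup equal to $G$. They account exactly for the sheaves and functions whose destabilising constant terms vanish.
\item[(4)] For $G=\GL_r$ and degree prime to $r$, these finitely many categories are $D(M_i\times B\mathbb G_m)$. Here the smooth projective varieties $M_i$ are the components of the $\mathbb G_m$-fixed locus in the moduli space of stable Higgs bundles.
\end{itemize}
\end{theorem*}

Thus a function on all $G$-bundles, however unstable, is determined by its Fourier coefficients at semistable objects, and these coefficients satisfy no relations. Semistable pairs are the objects of a \emph{reductive} GIT problem, with projective moduli spaces in the cases recalled in Remark \ref{rem:projective}. The theorem is a duality, and does not construct coarse moduli spaces of the unstable bundles themselves. At strictly semistable Higgs bundles we do not claim that $\cZ_\tau^\sst$ is smooth, or that $\dim\Theta(z)$ is constant.

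In Section 2, we review earlier work and define semistable pairs. We bound them uniformly in $t$ (Lemma \ref{lem:bounded}) and show that they change only at a discrete set of walls (Lemma \ref{lem:walls}).

In Section 3, we compare the pairs on a wall with those in an adjacent chamber (Proposition \ref{prop:wall}), by maximising a concave function on the set of filtrations. We then carry orthogonality and generation from $t\gg0$ across all walls. This proves (2) and (1), which are Theorems \ref{thm:plancherel} and \ref{thm:sod}. Full faithfulness also needs a boundary calculation, made in Appendix \ref{app}.

In Section 4, we study small $t$, and prove the assertions about it in (3) and (4). We also show that $\dim\Theta(z)$ does not jump at Higgs bundles without unipotent infinitesimal automorphisms, whatever the automorphisms of the underlying bundle (Proposition \ref{prop:theta}).

\section{The moduli problem and the dual problem}

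Points of stacks are $\Bbbk$-points unless $\Fq$ is mentioned. Parabolic and Levi subgroups are standard.

\subsection{The moduli problem}

A \emph{filtration} of a $G$-bundle $E$ is a pair $x=(\lambda,E_P)$, with $\lambda$ dominant and $E_P$ a reduction of $E$ to $P_\lambda$. Put $\Phi(x):=\Phi(\lambda,\deg E_P)$. Filtrations can be multiplied by positive real numbers.

The bundle $E$ is generically trivial, and parabolic reductions can be specified at the generic point of $C$. A generic trivialisation therefore attaches a filtration to each vector $w\lambda\in\fa$, with $w$ in the Weyl group, namely the one given by the coset $wP_\lambda$. These filtrations form an \emph{apartment}. By the Bruhat decomposition, any two filtrations lie in a common apartment.

We use three standard facts, for $G$ and for its Levi subgroups.
\begin{itemize}
\item[(B1)] The morphism $p:\Bun_P^d\to\Bun_G$ is representable, separated and of finite type, and $\Bun_B^\delta$ is quasi-compact. For dominant $\chi$, the numbers $\ip\chi{\deg E_B}$ are bounded above when $E$ lies in a quasi-compact family.
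\item[(B2)] There is $c_0\geq0$ such that every bundle has a Borel reduction whose degree $\delta$ satisfies $\ip\beta\delta\geq-c_0$ for all simple roots $\beta$ \cite{Har}.
\item[(B3)] On each apartment, the function $(\lambda,E_P)\mapsto\ip\lambda{\deg E_P}$ is continuous, linear on Weyl chambers and concave. This is the statement that the degrees of Borel reductions form a complementary polyhedron \cite[\S6]{Beh}.
\end{itemize}
Hence $\Phi$ is strictly concave on apartments. Its maximum is attained at the Harder-Narasimhan filtration.

\subsection{Jackson's and Qiao's moduli spaces and their duals}

On a curve, the moduli space of \cite{Jac,Qiao} maps to a product of moduli spaces of stable bundles. Its fibre over $(E_1,E_2)$ consists of the lines in $\Ext^1(E_2,E_1)$, provided that $\dim\Hom(E_2,E_1)$ has the prescribed value. Give $E_i$ the weight equal to its slope, and let $t$ be the difference of the slopes. Then every $\phi:E_1\to E_2\otimes\omega$ defines a semistable $t$-pair. So a single stack $\cZ_\tau^\sst$ contains the duals of these extension spaces, for all values of $\dim\Hom(E_2,E_1)$. As $t$ decreases, this stack exchanges points with those coming from other Harder-Narasimhan types.

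The closest earlier results on the dual side are of two kinds.
\begin{itemize}
\item McGerty and Nevins \cite{MN} decompose $D$-modules on a stack along a Kirwan-Ness stratification of its cotangent stack. Bellamy, Dodd, McGerty and Nevins \cite{BDMN} decompose quantisations of smooth symplectic varieties along the cells of a $\mathbb G_m$-action. Both methods are microlocal and work in characteristic zero. We treat the two steps together, in the presence of strictly semistable points, by explicit functors in every characteristic.
\item Schiffmann \cite{Schi} proved that, for coprime rank and degree, absolutely indecomposable bundles over $\Fq$ are counted by stable Higgs bundles. Yu \cite{Yu} relates this count to Arthur's truncated trace. These are equalities of numbers. In Theorem \ref{thm:coprime} the Higgs bundles index a basis of a space of automorphic functions.
\end{itemize}
Several ingredients are borrowed. Fourier transform on spaces of extensions is due to Drinfeld and Laumon \cite{Lau}. Deforming the cocharacter that defines a Fourier coefficient is the method of \cite{GGKPS}. The optimisation follows Kempf and Behrend \cite{Beh}, and its limit as $t\to0$ is modelled on Simpson's filtrations \cite{Sim}.

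\subsection{The dual problem}

By the commutator relations, $N^+$ and $N$ are normal in $P$, and $U$ acts trivially on the vector group $V=N/N^+$. The group $L$ acts linearly on $V$, because it commutes with a cocharacter having a single positive weight on $V$. So $V\cong\fg_t$ in every characteristic.

For $\mu\in\fa$ dominant for $L$, let $Q_\mu\subseteq L$ be its parabolic subgroup, and let $V^{\mu>0}$ be the sum of the positive $\mu$-weight spaces in $V$.

\begin{definition}\label{def:ss}
A $t$-pair $(F,\phi)$ of weight $\lambda$ is \emph{semistable} if
\begin{equation}
\ip\mu{\deg F_Q-\lambda}\leq0
\end{equation}
for every $L$-dominant $\mu$ and every reduction $F_Q$ to $Q=Q_\mu$ such that $\phi$ vanishes on $F_Q(V^{\mu>0})$. The case $Q=L$ is included.
\end{definition}

The definition also makes sense for rational $\phi$, and for $t=0$ with $V=\fg_0$. A semistable $0$-pair of weight $\lambda$ is a semistable Higgs $L$-bundle of degree $\lambda$. The pair $(F,0)$ is semistable if and only if $F$ is semistable of degree $\lambda$.

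\begin{remark}\label{rem:projective}
Over $\mathbb C$, for an inner product induced by a suitable faithful representation, these pairs are semistable decorated bundles in the sense of \cite[\S2.8]{Schm}. Their GIT moduli spaces are projective, since $L$ has no non-constant invariants on $V^*$. For $\GL_r$ they are holomorphic chains, which have projective moduli spaces in any characteristic \cite{AC}. The proofs below do not use this.
\end{remark}

\begin{lemma}\label{lem:open}
There is a finite set $\Xi\subseteq\fa$ of rational vectors, depending only on $G$, such that it suffices to take $\mu\in\Xi$ in Definition \ref{def:ss}. Semistability is an open condition.
\end{lemma}
\begin{proof}
Let $\Xi$ contain generators of every closed face of the arrangement of root hyperplanes. Write a destabilising $\mu$ as a non-negative combination of $\mu_i\in\Xi$ in the closure of its face. Then $Q_\mu\subseteq Q_{\mu_i}$ and $V^{\mu_i>0}\subseteq V^{\mu>0}$, so some $\mu_i$ destabilises.

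In a quasi-compact family, (B1) leaves finitely many degrees for the destabilising reductions with a given $\mu$. Hence the unstable locus is constructible. In a one-parameter family, a reduction of the general member has a limit at the generic point of the special curve. The vanishing of $\phi$ persists. The number $\ip\mu{\deg F_Q}$ can only increase, since it is a positive multiple of the degree of a saturated Pl\"ucker line. So the unstable locus is closed.
\end{proof}

\begin{lemma}\label{lem:bounded}
There is a constant $c$, independent of $t>0$, with the following property. If $(F,\phi)$ is a semistable $t$-pair of weight $\lambda$, then $F$ has a Borel reduction of degree $\delta$ with $|\delta-\lambda|\leq c$. In particular $|\deg F-\lambda|\leq c$, and each $\cZ_\tau^\sst$ is quasi-compact. For $t\gg0$, every semistable $t$-pair has $H^1(C,F(\fg_a))=0$ for all $a\geq t$, and hence $\phi=0$.
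\end{lemma}
\begin{proof}
Take the reduction given by (B2) for $L$. Let $h$ bound the heights of the roots, put $c_1:=2g-2+hc_0$, and let $S$ be the set of roots $\alpha$ of $V$ with $\ip\alpha\delta\leq c_1$.

Let $\alpha$ be a root of $V$ outside $S$. Every root $\alpha'$ obtained from $\alpha$ by adding simple roots of $L$ has $\ip{\alpha'}\delta>2g-2$. These roots span a $(B\cap L)$-submodule of $V$, and $\phi$ vanishes on the associated bundle for reasons of degree.

Semistability therefore gives $\ip\mu{\delta-\lambda}\leq0$ whenever $\mu$ is $L$-dominant and $\ip\alpha\mu\leq0$ for all $\alpha\in S$. By Farkas' lemma,
\begin{equation}
\delta-\lambda=\sum_{\alpha\in S}a_\alpha\alpha-\sum_\beta b_\beta\beta,\qquad a_\alpha,b_\beta\geq0,
\end{equation}
where $\beta$ runs over the simple roots of $L$. By Carath\'eodory's theorem we may assume that the roots which occur are linearly independent. Then $\sum a_\alpha+\sum b_\beta\leq c_2|\delta-\lambda|$, with $c_2$ depending only on the root system. Thus
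\begin{equation}
|\delta-\lambda|^2=\sum a_\alpha(\ip\alpha\delta-t)-\sum b_\beta\ip\beta\delta\leq\max(c_0,c_1)\,c_2\,|\delta-\lambda|.
\end{equation}
This gives $c$. The vector $\deg F-\lambda$ is the projection of $\delta-\lambda$ to $\fa_L$, and quasi-compactness follows from (B1). Finally, for $a\geq t$ the bundle $F(\fg_a)$ is filtered by line bundles of degrees $\ip\alpha\delta\geq t-c|\alpha|$.
\end{proof}

The signs of $\ip\alpha\lambda$ and $\ip\alpha\lambda-t$, for all roots $\alpha$, divide the set of $(\lambda,t)$ with $\lambda$ dominant and $t>0$ into finitely many \emph{cells}. The groups $P,N,N^+$ depend only on the cell $\sigma$. Let $\fa_\sigma$ be the common kernel of the roots with $\ip\alpha\lambda\in\{0,t\}$. The component of $\lambda$ orthogonal to $\fa_\sigma$ is $t\eta$, for a rational vector $\eta$ depending only on $\sigma$. Hence
\begin{equation}\label{eq:nu}
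d-\lambda\perp\fa_\sigma\quad\Longrightarrow\quad\lambda=\nu+t\eta,\ \text{ where $\nu$ is the projection of $d$ to }\fa_\sigma.
\end{equation}
This applies to every $t$-type, by taking $\pm\mu\in\fa_\sigma$ in Definition \ref{def:ss}. All degrees, and all their projections $\nu$, lie in one rational lattice $\Lambda$. By Lemma \ref{lem:bounded}, only finitely many $t$-types have $|\lambda|$ below a given bound.

\begin{lemma}\label{lem:walls}
There is a positive integer $n$ with the following property. Let $s,t$ lie in the same component of $\mathbb R_{>0}\setminus\frac1n\mathbb Z$, and let $(\nu+t\eta,d)$ be a $t$-type. Then $(\nu+s\eta,s)$ and $(\nu+t\eta,t)$ lie in the same cell, and they have the same semistable pairs of degree $d$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:open}, both assertions depend only on the signs of
\begin{equation}
\ip\alpha{\nu+s\eta},\qquad\ip\alpha{\nu+s\eta}-s,\qquad\ip\mu{d'-\nu-s\eta}\qquad(\mu\in\Xi,\ d'\in\Lambda).
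\end{equation}
Each has the form $a+bs$, where $a$ is rational with bounded denominator and $b$ lies in a finite set of rational numbers. The zeros of the non-constant ones have a common denominator $n$.
\end{proof}

We call these components \emph{chambers}, and their positive endpoints \emph{walls}.

\section{Fourier transforms for graded unipotent groups}

\subsection{Optimal filtrations}

Let $E$ be a $G$-bundle and let $\xi:E(\fg)\dashrightarrow\omega$ be a rational homomorphism. For $t\geq0$, call a filtration $x=(\lambda,E_P)$ \emph{$t$-admissible} if $\xi$ vanishes on $E_P(\fg_{>t})$. Then $\xi$ induces a rational $t$-pair $\mathrm{gr}_x=(F,\phi)$ of weight $\lambda$, with $F=E_P/U$. If $\xi$ is regular, so is $\phi$.

\begin{proposition}\label{prop:optimal}
The function $\Phi$ attains its maximum on the $t$-admissible filtrations at a unique point, which we call \emph{$t$-optimal}. A $t$-admissible $x$ is $t$-optimal if and only if $\mathrm{gr}_x$ is semistable.
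\end{proposition}
\begin{proof}
In an apartment, let $S$ be the set of roots on whose root spaces $\xi$ is non-zero. The admissible points form the convex polyhedron $\{x:\ip\alpha x\leq t\text{ for }\alpha\in S\}$, which contains $0$. Together with (B3), this gives uniqueness.

Every admissible filtration lies in the dominant chamber of some trivialisation. On that chamber $\Phi=\Phi(-,\delta)$, where $\delta$ is the degree of a Borel reduction. The central part of $\delta$ is fixed, and its pairings with the fundamental weights are discrete and bounded above. By Dickson's lemma, for each of the finitely many $S$, all the $\delta$ that occur are dominated by finitely many of them. So the supremum is the largest of finitely many maxima of strictly concave quadratic functions on polyhedra, and it is attained.

Let $x$ be admissible, with $\mathrm{gr}_x=(F,\phi)$. A segment starting at $x$ in an apartment begins with filtrations $x_\epsilon$ of weights $\lambda+\epsilon\mu$, where $\mu$ is $L$-dominant. Their parabolic subgroup is $Q_\mu\ltimes U$, so they correspond to a reduction $F_Q$ of $F$. Every $(\mu,F_Q)$ arises in this way. For small $\epsilon>0$, the weights greater than $t$ span $\fg_{>t}\oplus V^{\mu>0}$. Hence $x_\epsilon$ is admissible exactly when $\phi$ vanishes on $F_Q(V^{\mu>0})$. Moreover
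\begin{equation}\label{eq:derivative}
\Phi(\lambda+\epsilon\mu,\deg F_Q)-\Phi(\lambda,\deg F)=\epsilon\ip\mu{\deg F_Q-\lambda}-\tfrac12\epsilon^2|\mu|^2.
\end{equation}
So $\mathrm{gr}_x$ is semistable if and only if $\Phi$ increases along no admissible segment from $x$. By concavity, this means that $x$ is optimal.
\end{proof}

Say that $(\lambda,t)$ \emph{refines} $(\lambda_0,t_0)$, where $t_0>0$, if the latter lies in the closure of the cell of the former. Marking the groups of $(\lambda_0,t_0)$ by a subscript $0$, we then have
\begin{equation}
P\subseteq P_0,\qquad N_0^+\subseteq N^+\subseteq N\subseteq N_0.
\end{equation}
Put $Q:=P\cap L_0$. A $Q$-bundle $F_Q$ with a map $\phi_0:F_Q(V_0)\to\omega$ vanishing on $F_Q(N^+/N_0^+)$ induces a $t$-pair of weight $\lambda$. For $\tau=(\lambda,d)$, let $\cW_\tau$ be the stack of those $(F_Q,\phi_0)$ for which the induced pair lies in $\cZ_\tau^\sst$.

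Now let $t$ lie in a chamber $I$ with a wall $t_0$. For a $t$-type $\tau=(\nu+t\eta,d)$, put $\lambda_0:=\nu+t_0\eta$, let $d_0$ be the projection of $d$ to $\fa_{L_0}$, and put $\tau_0:=(\lambda_0,d_0)$. By Lemma \ref{lem:walls}, $(\lambda,t)$ refines $(\lambda_0,t_0)$.

\begin{proposition}\label{prop:wall}
Extension of structure group from $Q$ to $L_0$ defines a morphism
\begin{equation}
\pi:\coprod_{t\text{-types }\tau}\cW_\tau\to\coprod_{t_0\text{-types }\tau_0}\cZ_{\tau_0}^\sst.
\end{equation}
It is representable, separated and of finite type, and each fibre has exactly one point.
\end{proposition}
\begin{proof}
We first observe that limits of optimal filtrations are optimal. Let $\xi$ be regular, and let $(\nu+t\eta,E_P)$ be $t$-optimal. By Lemma \ref{lem:walls} and Proposition \ref{prop:optimal}, $x_s:=(\nu+s\eta,E_P)$ is $s$-optimal for all $s\in I$. Its limit $x_0$ as $s\to t_0$ is $t_0$-admissible. If $y$ is $t_0$-admissible, then $(s/t_0)y$ is $s$-admissible, so $\Phi(x_s)\geq\Phi((s/t_0)y)$. In the limit $\Phi(x_0)\geq\Phi(y)$.

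Given a $t_0$-pair $(F_0,\phi_0)$, let $E:=F_0\times^{L_0}G$. Let $\xi$ be $\phi_0$ on $F_0(\fg_{t_0})$ and zero on the other summands. The split filtration $x^0$ of weight $\lambda_0$ is $t_0$-admissible, with graded pair $(F_0,\phi_0)$.

Suppose that $(F_0,\phi_0)$ comes from $(F_Q,\phi_0)\in\cW_\tau$. Then $(\lambda,F_Q\times^QP)$ is $t$-admissible with semistable graded pair, so it is $t$-optimal. Its limit is $x^0$, so $(F_0,\phi_0)$ is semistable and $\pi$ is defined. Uniqueness of the $t$-optimal filtration shows that each fibre has at most one point.

Conversely, let $(F_0,\phi_0)$ be semistable, and let $x$ be the $t$-optimal filtration of $(E,\xi)$. Its limit is $t_0$-optimal, so it equals $x^0$. Thus $x$ comes from a reduction $F_Q$ of $F_0$, and $(F_Q,\phi_0)$ is a point of some $\cW_\tau$.

Only finitely many $\tau$ lie over $\tau_0$, since $|\lambda-\lambda_0|$ is bounded. The remaining assertions follow from (B1).
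\end{proof}

\subsection{Some definitions for Fourier transforms}

Fix $(\lambda,t)$ with $t>0$, and consider
\begin{equation}
\Bun_P\xrightarrow{\ \kappa\ }\cX:=\Bun_{P/N^+}\to\Bun_{P/N}.
\end{equation}
The second arrow is a torsor under the Picard stack $R\Gamma(C,F(V))[1]$, and $\kappa$ is a composite of torsors of the same kind. Smooth locally, such a torsor is a quotient $[\mathcal V^1/\mathcal V^0]$ of vector bundles. Hence $\kappa^*$ is fully faithful. By base change applied to $K\to\kappa^!\kappa_!K$, its image consists of the objects that are constant on every fibre of $\kappa$. We call these objects \emph{invariant}.

Let $\cZ$ be the stack of all $t$-pairs of weight $\lambda$, and put $\cY:=\cZ\times_{\Bun_L}\Bun_{P/N}$. Pushing out the torsor $\cX$ along $\phi:H^1(F(V))\to H^1(\omega)=\mathbb G_a$ gives a $\mathbb G_a$-torsor $\mathcal A\to\cY$. Let $\mathcal L_\psi$ be an Artin-Schreier sheaf, or the exponential $D$-module, on $\mathbb G_a$. Let $D_\psi(\cY)\subseteq D(\mathcal A)$ consist of the $(\mathbb G_a,\mathcal L_\psi)$-equivariant objects. Pulling back, tensoring with $\mathcal L_\psi$ and taking $!$-pushforward along $\cX\times_{\Bun_{P/N}}\cY\times\mathbb G_a\to\mathcal A$ defines
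\begin{equation}
\mathrm{FT}:D(\cX)\xrightarrow{\ \sim\ }D_\psi(\cY).
\end{equation}
That this is an equivalence can be checked smooth locally on $\Bun_{P/N}$. There it is, up to shift, the usual Fourier transform on $\mathcal V^1$ \cite{KL}. It exchanges $\mathcal V^0$-invariant objects with objects supported on $\ker(\mathcal V^{1*}\to\mathcal V^{0*})$, which is $\cY$ by Serre duality.

For any $K\in D(\Bun_P)$ put $\widehat K:=\mathrm{FT}(\kappa_!K)$. Its $*$-stalks are the \emph{coefficients} of $K$. Each is the compactly supported cohomology of $K\otimes\phi^*\mathcal L_\psi^{-1}$ on a fibre of $\Bun_P\to\Bun_{P/N}$.

\begin{definition}
For a $t$-type $\tau=(\lambda,d)$, let $\cD_\tau\subseteq D(\Bun_P^d)$ consist of the invariant objects whose coefficients vanish outside $\cY_\tau^\sst$. Thus $\cD_\tau\cong D_\psi(\cY_\tau^\sst)$, and $\Poinc_\tau$ is the restriction of $p_!$ to $\cD_\tau$. An object of $D(\Bun_P^d)$ is \emph{negligible} if its coefficients vanish on $\cY_\tau^\sst$.
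\end{definition}

By Lemma \ref{lem:bounded}, $\Poinc_\tau$ takes values in $D_!(\Bun_G)$.

Suppose that $(\lambda,t)$ refines $(\lambda_0,t_0)$, and let $\rho:\Bun_P\to\Bun_{P_0}$ be the natural morphism. The tower $\Bun_P\to\Bun_{P/N_0^+}\to\Bun_{P/N_0}$ is the base change of the corresponding tower for $P_0$ along $\Bun_Q\to\Bun_{L_0}$. So $K\in D(\Bun_P)$ has a second transform $\widehat K^0$, defined on
\begin{equation}
\cY^0:=\cY_0\times_{\Bun_{L_0}}\Bun_Q.
\end{equation}
By base change, this transform turns $\rho^*$ and $\rho_!$ into $*$-pullback and $!$-pushforward along $\cY^0\to\cY_0$. Let $\cY'\subseteq\cY^0$ be the closed substack where $\phi_0$ vanishes on $F_Q(N^+/N_0^+)$. It maps to $\cZ$.

\begin{lemma}\label{lem:change}
Let $K\in D(\Bun_P)$.
\begin{itemize}
\item[(1)] $K$ is invariant if and only if it descends to $\Bun_{P/N_0^+}$ and $\widehat K^0$ vanishes outside $\cY'$.
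\item[(2)] For a point $z\in\cZ$, $\widehat K$ vanishes at all points of $\cY$ over $z$ if and only if $\widehat K^0$ vanishes at all points of $\cY'$ over $z$.
\end{itemize}
\end{lemma}
\begin{proof}
Both statements can be checked over each point of $\Bun_{P/N_0}$. Choose a lift of this point to $\Bun_P$. The fibres of $\Bun_{P/N_0^+}\to\Bun_{P/N^+}\to\Bun_{P/N}$ are then gerbes, banded by vector groups, over the vector spaces
\begin{equation}
H:=H^1(F_Q(V_0))\twoheadrightarrow H^+:=H^1(F_Q(N_0/N^+))\twoheadrightarrow\overline H:=H^1(F_Q(N_0/N)).
\end{equation}
Such gerbes do not change the category of sheaves. The fibre of $\cY'$ is $(H^+)^*\subseteq H^*$. A sheaf on $H$ descends to $H^+$ if and only if its transform is supported on $(H^+)^*$. This proves (1).

For (2), let $K^+$ be the $!$-pushforward of $K$ to $H^+$. Its transform is $\widehat K^0$ on $(H^+)^*$. The kernel $H'$ of $H^+\to\overline H$ is the image of $H^1(F(V))$. If $\phi$ does not factor through $H'$, then all coefficients $\widehat K(h,\phi)$ with $h\in\overline H$ vanish, and no point of $(H^+)^*$ lies over $\phi$. Otherwise $h\mapsto\widehat K(h,\phi)$ is, up to shift, the partial transform of $K^+$ along $H'$. Its transform in $h$ is the restriction of $\widehat K^0$ to the affine space of extensions of $\phi$. So the two vanish together.
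\end{proof}

\subsection{Crossing the walls}

For a separated representable morphism $f$, restriction to the diagonal gives a map $f^*f_!A\to A$. It equals the composite $f^*f_!A\to f^*f_*A\to A$, and it is compatible with composition of morphisms.

Let $t$ lie in a chamber with a wall $t_0$. We now write $\rho$ for the morphism $\coprod_\tau\Bun_P^d\to\coprod_{\tau_0}\Bun_{P_0}^{d_0}$. An object on one term of such a union is extended by zero to the others.

\begin{lemma}\label{lem:step}
The following hold:
\begin{itemize}
\item[(1)] $\rho_!\cD_\tau\subseteq\cD_{\tau_0}$, and these images, for $\tau$ over $\tau_0$, generate $\cD_{\tau_0}$;
\item[(2)] $K$ is negligible if and only if $\rho^*K$ is;
\item[(3)] for $A\in\cD_\tau$, the cone of $\rho^*\rho_!A\to A$ is negligible.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\widetilde\cW_\tau\subseteq\cY^0$ be the preimage of $\cW_\tau$. By Lemma \ref{lem:change}, $\cD_\tau$ consists of the objects $A$ that descend to $\Bun_{P/N_0^+}$ and have $\widehat A^0=0$ outside $\widetilde\cW_\tau$. By the same lemma, an object is negligible if and only if its second transform vanishes on $\widetilde\cW_\tau$.

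The morphism $\widetilde\pi:\coprod\widetilde\cW_\tau\to\coprod\cY_{\tau_0}^\sst$ is a base change of $\pi$, so each fibre has one point. Taking stalks gives (2), (3) and the inclusion in (1). Each $\cY_{\tau_0}^\sst$ has a finite stratification over whose strata $\widetilde\pi$ is finite, and hence a universal homeomorphism. So the image of $\widetilde\pi_!$ generates.
\end{proof}

\begin{proposition}\label{prop:orth}
Let $t>0$, and let $p:\coprod_\tau\Bun_P^d\to\Bun_G$ be taken over all $t$-types.
\begin{itemize}
\item[(O)] For $A\in\cD_\tau$, the cone of $p^*p_!A\to A$ is negligible on every term of the union.
\item[(G)] The objects $p_!A$ with $A\in\cD_\tau$ generate $D_!(\Bun_G)$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $t\gg0$. By Lemma \ref{lem:bounded}, the semistable pairs are the $(F,0)$ with $F$ semistable of degree $\lambda$. Over such $F$, the fibres of $\Bun_P\to\Bun_{P/N}$ are classifying stacks of connected unipotent groups. So $\cD_\tau$ consists of the extensions by zero from the open substack $\Bun_P^{\lambda,\sst}$ where $F$ is semistable, and negligible means zero on this substack. By Proposition \ref{prop:optimal} with $\xi=0$, each fibre of $\coprod\Bun_P^{\lambda,\sst}\to\Bun_G$ has one point. This is the Harder-Narasimhan stratification, and (O) and (G) follow as in Lemma \ref{lem:step}.

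Finitely many walls separate any $t>0$ from this range. It therefore suffices to show that the assertions for $t$ in a chamber are equivalent to those for a wall $t_0$ of that chamber. We have $p=p_0\rho$. For (G), apply Lemma \ref{lem:step}(1). For (O), factor the map as
\begin{equation}
\rho^*(p_0^*p_{0!})\rho_!A\to\rho^*\rho_!A\to A.
\end{equation}
By Lemma \ref{lem:step}(2) and (3), (O) holds for $A$ if and only if it holds for $\rho_!A$. The objects satisfying (O) form a triangulated subcategory, so Lemma \ref{lem:step}(1) finishes the proof.
\end{proof}

\subsection{Theorem for functions}\label{sec:functions}

Let $\Bbbk=\overline{\mathbb F}_q$, with $C$ defined and $G$ split over $\Fq$. Fix a non-trivial character $\psi:\Fq\to\mathbb C^\times$. We give each object of a groupoid the mass $1/|\Aut|$, and we write $p_!$ for summation over reductions, which is adjoint to $p^*$. Coefficients of functions are defined by finite Fourier transforms. Lemma \ref{lem:change} holds for them with the same proof.

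For $z=(F,\phi)\in\cZ(\Fq)$, consider the fibre of $\Bun_P(\Fq)\to\Bun_L(\Fq)$ over $F$. Let $\Theta(z)$ be the Hilbert space of functions on this fibre which descend to $\cX$ and transform under $H^1(C,F(V))$ by $\psi\circ\phi$. Let $\mathcal S_\tau$ be the space of invariant functions on $\Bun_P^d(\Fq)$ whose coefficients vanish at unstable pairs. Decomposing into characters gives
\begin{equation}\label{eq:theta}
\mathcal S_\tau=\bigoplus_{z\in\cZ_\tau^\sst(\Fq)/\cong}\Theta(z)^{\Aut(z)},\qquad\|(\theta_z)\|^2=\sum_z\frac{\|\theta_z\|^2}{|\Aut(z)|}.
\end{equation}

\begin{theorem}\label{thm:plancherel}
For every $t>0$, the map $p_!:\bigoplus_\tau\mathcal S_\tau\to\Fun_c(\Bun_G(\Fq))$ is a unitary isomorphism.
\end{theorem}
\begin{proof}
A representable morphism over $\Fq$ whose geometric fibres have one point induces an equivalence on $\Fq$-points. For $t\gg0$, the theorem is therefore the Harder-Narasimhan decomposition of $\Bun_G(\Fq)$.

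Let $t$ lie in a chamber with a wall $t_0$. The fibre of $\Bun_P\to\Bun_Q$ over $F_Q$ is the fibre of $\Bun_{P_0}\to\Bun_{L_0}$ over the induced bundle. By Lemma \ref{lem:change}, decomposing into characters of $H^1(F_Q(V_0))$ gives
\begin{equation}\label{eq:thetaW}
\mathcal S_\tau=\bigoplus_{w\in\cW_\tau(\Fq)/\cong}\Theta(\pi w)^{\Aut(w)},
\end{equation}
with norm as in \eqref{eq:theta}. In these terms, $\rho_!$ sums over the fibres of $\pi$. By Proposition \ref{prop:wall}, $\pi$ is an equivalence on $\Fq$-points. Hence $\rho_!:\bigoplus\mathcal S_\tau\to\bigoplus\mathcal S_{\tau_0}$ is a unitary isomorphism, and we cross the walls as before.
\end{proof}

\subsection{Theorem for sheaves}

Let $t>0$ be rational. Property (O) controls the coefficients of a Poincar\'e series at semistable pairs. To compute morphisms we also need some of the others.

\begin{lemma}\label{lem:vanishing}
Let $M$ lie in the image of $\Poinc_{\tau'}$. Let $\lambda$ be any dominant vector, let $d$ be any degree, and consider $p^*M$ on $\Bun_{P_\lambda}^d$.
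\begin{itemize}
\item[(1)] If $\Phi(\lambda,d)>\Phi(\tau')$, all its coefficients vanish.
\item[(2)] If $\Phi(\lambda,d)\geq\Phi(\tau')$, its coefficients at unstable pairs vanish.
\end{itemize}
The same holds for functions in $p_!\mathcal S_{\tau'}$.
\end{lemma}
\begin{proof}
Call $(\lambda,d)$ \emph{active} if some coefficient of $p^*M$ is non-zero. We make two observations.

(a) Suppose that a coefficient at an unstable pair is non-zero. Choose a destabilising $(\mu,F_Q)$, and put $\lambda_1:=\lambda+\epsilon\mu$ and $d_1:=\deg F_Q$, with $\epsilon>0$ small. Then $(\lambda_1,t)$ refines $(\lambda,t)$, and $F_Q$ lifts our point to $\cY'$. By Lemma \ref{lem:change}(2), $(\lambda_1,d_1)$ is active. By \eqref{eq:derivative}, $\Phi(\lambda_1,d_1)>\Phi(\lambda,d)$.

(b) Let $(\lambda,d)$ be active. Among the $\lambda_0$ such that $(\lambda,t)$ refines $(\lambda_0,t)$, take the one maximising $\Phi(\lambda_0,d)$. Let $d_0$ be the projection of $d$ to $\fa_{L_0}$. By Lemma \ref{lem:change}(2), $(\lambda_0,d_0)$ is active. It satisfies $\Phi(\lambda_0,d_0)\geq\Phi(\lambda,d)$, and also the hypothesis of \eqref{eq:nu}.

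Since $t$ is rational, the values of $\Phi$ on pairs $(\lambda,d)$ as in \eqref{eq:nu} have bounded denominator. On active pairs $\Phi$ is bounded above by (B1), because $M$ vanishes outside a quasi-compact open. So if active pairs exist, (b) shows that $\Phi$ attains a maximum on them.

Take a maximiser. By (a), its non-zero coefficients occur at semistable pairs. So it is a $t$-type, and by (O) it equals $\tau'$. This proves (1), and (2) follows from (1) and (a). For functions, use Theorem \ref{thm:plancherel} in place of (O).
\end{proof}

\begin{theorem}\label{thm:sod}
The functors $\Poinc_\tau$ are fully faithful, and their images generate $D_!(\Bun_G)$. If $\tau\neq\tau'$ and $\Phi(\tau)\geq\Phi(\tau')$, then $\RHom(\Poinc_{\tau'}A',\Poinc_\tau A)=0$ for all $A,A'$.
\end{theorem}
\begin{proof}
Generation is (G). Let $\tau=(\lambda,d)$ satisfy $\Phi(\tau)\geq\Phi(\tau')$, where we allow $\tau=\tau'$. Let $A\in\cD_\tau$ and $M:=\Poinc_{\tau'}A'$.

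By Proposition \ref{prop:boundary}, on a quasi-compact open outside which $M$ vanishes, the cone of $p_!A\to p_*A$ is a finite extension of objects $p_*\kappa^!A_1$. Here $A_1$ lives on $\Bun_{P/N^+}^{d_1}$ and $\Phi(\lambda,d_1)>\Phi(\tau)$. By Lemma \ref{lem:vanishing}(1),
\begin{equation}
\RHom(M,p_*\kappa^!A_1)=\RHom(\kappa_!p^*M,A_1)=0.
\end{equation}
Writing $A=\kappa^!A_0$, we obtain
\begin{equation}
\RHom(M,p_!A)=\RHom(M,p_*A)=\RHom(\kappa_!p^*M,A_0).
\end{equation}

By Lemma \ref{lem:vanishing}(2), the coefficients of $p^*M$ on $\Bun_P^d$ vanish at unstable pairs. If $\tau\ne\tau'$, they also vanish at semistable pairs by (O), so $\kappa_!p^*M=0$. If $\tau=\tau'$, the map $p^*p_!A'\to A'$ is an isomorphism on all coefficients, so it becomes an isomorphism after $\kappa_!$. The composite
\begin{equation}
\RHom(A',A)\to\RHom(p_!A',p_!A)\xrightarrow{\ \sim\ }\RHom(p^*p_!A',A)
\end{equation}
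is induced by this map, and is therefore an isomorphism.
\end{proof}

\section{Bundles of arbitrary length}

From now on $t$ is a rational number in the first chamber $(0,1/n)$. By Lemma \ref{lem:walls}, the stacks $\cZ_\tau^\sst$, the categories $\cD_\tau$ and the spaces $\mathcal S_\tau$ do not depend on $t$.

\subsection{Systems of Hodge bundles}

\begin{lemma}\label{lem:hodge}
Let $(F,\phi)$ be semistable of type $(\nu+t\eta,d)$. Then $\nu$ is dominant, $P\subseteq P_\nu=L_\nu\ltimes U_\nu$, and $U_\nu\subseteq N^+$. The bundle $F\times^LL_\nu$, with $\phi$ extended by zero, is a semistable Higgs $L_\nu$-bundle of degree $\nu$, fixed by scaling.
\end{lemma}
\begin{proof}
The cell of $(\nu+s\eta,s)$ is constant for $0<s<1/n$. Letting $s\to0$ gives the first assertions. The limit argument in the proof of Proposition \ref{prop:wall} also works for $t_0=0$, since a $0$-admissible filtration is $s$-admissible for every $s$. So the split filtration of weight $\nu$ on $F\times^LG$ is $0$-optimal, and Proposition \ref{prop:optimal} gives semistability. A multiple of $\eta$ is a central cocharacter of $L$ which scales $\phi$ with non-zero weight.
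\end{proof}

Call a type \emph{central} if $\nu\in\fa_G$, that is, if $L_\nu=G$. Then $\nu$ is the degree of the $G$-bundle, so there are finitely many central types in each degree.

The \emph{constant term} of a sheaf or function at $(P,d)$ is its $*$-pullback to $\Bun_P^d$, followed by $!$-pushforward to $\Bun_L^d$. Call $(P,d)$ \emph{destabilising} if $P=P_\mu$ for a dominant $\mu\perp\fa_G$ with $\ip\mu d>0$. Call a sheaf or function \emph{truncated} if all its destabilising constant terms vanish. Cusp forms are truncated. For $\GL_r$, a function is truncated if it sums to zero over $\Ext^1(E'',E')$ whenever $E'$ has larger slope than $E''$.

\begin{theorem}\label{thm:truncated}
Fix a degree $e\in\fa_G$. The truncated objects of $D_!(\Bun_G^e)$ form the triangulated subcategory generated by the images of $\Poinc_\tau$, for the central types $\tau$ of degree $e$. Over $\Fq$, the truncated functions on $\Bun_G^e(\Fq)$ form the finite dimensional space $\bigoplus p_!\mathcal S_\tau$, summed over the same types.
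\end{theorem}
\begin{proof}
Let $\tau'$ be central of degree $e$. Then $\Phi(\tau')\to\frac12|e|^2$ as $t\to0$. Let $(P_\mu,d)$ be destabilising, with $d$ projecting to $e$. For small fixed $s>0$, the vector $\lambda:=e+s\mu$ has
\begin{equation}
\Phi(\lambda,d)=\tfrac12|e|^2+s\ip\mu d-\tfrac12s^2|\mu|^2>\tfrac12|e|^2.
\end{equation}
Choose $t$ so small that $\Phi(\lambda,d)>\Phi(\tau')$, and that $N^+$ is the whole unipotent radical of $P_\lambda=P_\mu$. By Lemma \ref{lem:vanishing}(1), Poincar\'e series of type $\tau'$ have no constant term at $(P_\mu,d)$. So they are truncated.

Conversely, let $\tau$ be non-central. Then $(P_\nu,\nu)$ is destabilising. Since $U_\nu\subseteq N^+$, the coefficients of type $\tau$ factor through this constant term, so they vanish on truncated sheaves and functions. By Theorem \ref{thm:sod}, a sheaf in $D_!(\Bun_G^e)$ has a finite filtration with at most one graded piece of each type. By (O), the piece of type $\tau$ vanishes when the coefficients on $\cY_\tau^\sst$ do. This proves the first assertion.

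Given a truncated function, subtract its orthogonal projection to the central summands. The difference is orthogonal to every $p_!\mathcal S_\tau$, so it is zero by Theorem \ref{thm:plancherel}.
\end{proof}

\subsection{Unipotent automorphisms}

The spaces $H^0(F(\fg_a))$ with $a>0$ are the ones that jump in non-reductive GIT. The hypothesis below concerns only the sections that also preserve the Higgs field. We work over $\Fq$ as in Section \ref{sec:functions}.

\begin{proposition}\label{prop:theta}
Let $z=(F,\phi)$. Suppose that $\phi([x,-]):F(\fg_{t-a})\to\omega$ is non-zero for every $0<a<t$ and every non-zero $x\in H^0(F(\fg_a))$. Then $\dim\Theta(z)=q^m$, where $m=-\sum_{0<a<t}\chi(C,F(\fg_a))$ depends only on the type.
\end{proposition}
\begin{proof}
Let $\mathbb K$ be the function field, with ad\`eles $\mathbb A\supseteq\mathbb O$. Let $\mathcal U$ be the twist of $U/N^+$ by $F$, with central subgroup $\mathcal V=F(V)$ and quotient $\overline{\mathcal U}$. Then $\Theta(z)$ consists of the functions on $\mathcal U(\mathbb K)\backslash\mathcal U(\mathbb A)/\mathcal U(\mathbb O)$ on which $\mathcal V(\mathbb A)$ acts by $\psi\phi$.

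Define $f$ on $\mathcal U(\mathbb A)$ by $f(vk)=\psi\phi(v)$ on $\mathcal V(\mathbb A)\mathcal U(\mathbb O)$, and by zero elsewhere. The function $\gamma\mapsto f(u^{-1}\gamma u)$ is a character of the stabiliser of $u\overline{\mathcal U}(\mathbb O)$ in $\overline{\mathcal U}(\mathbb K)$. The double coset of $u$ contributes one dimension if this character is trivial, and none otherwise. Giving $\overline{\mathcal U}(\mathbb O)$ volume 1, we get
\begin{equation}
\dim\Theta(z)=\int_{\overline{\mathcal U}(\mathbb K)\backslash\overline{\mathcal U}(\mathbb A)}\ \sum_{\gamma\in\overline{\mathcal U}(\mathbb K)}f(u^{-1}\gamma u)\,du.
\end{equation}
The term $\gamma=1$ contributes the total volume $q^m$.

Group the other $\gamma$ by their leading term $x$, a non-zero rational section of some $F(\fg_a)$. The partial sum for $x$ is zero unless $x$ is regular. Right translation of $u$ by an ad\`ele of weights at least $t-a$, with component $y$ of weight $t-a$, multiplies the partial sum by $\psi\phi([x,y])$. This character of $y$ is non-trivial, so the partial sum integrates to zero.
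\end{proof}

\subsection{Vector bundles}

Let $G=\GL_r$. A reduction as in Definition \ref{def:ss} is a flag of graded $\phi$-invariant subbundles. So a pair $(\bigoplus E_a,\phi)$ is semistable if and only if
\begin{equation}\label{eq:chain}
\deg S\leq\sum_aa\cdot\mathrm{rk}\,S_a
\end{equation}
for all such subbundles $S$, with equality for the whole bundle.

\begin{remark}
For $\GL_r$ the twist can always be removed. Take $\lambda_0:=t\lfloor\lambda/t\rfloor$ coordinatewise. Then $(\lambda,t)$ refines $(\lambda_0,t)$, and $N_0=U_0$. The split bundle trivialises the $\mathbb G_a$-torsor, so Lemma \ref{lem:change} gives $\cD_\tau\cong D(\cW_\tau)$ for this refinement. The summands in \eqref{eq:thetaW} are then lines. So Theorem \ref{thm:plancherel} gives an orthogonal basis of Poincar\'e series for all finitely supported functions, in every rank and degree.
\end{remark}

Now let $e$ be an integer prime to $r$. The stable Higgs bundles of rank $r$ and degree $e$ have a smooth quasi-projective fine moduli space, which is proper over the Hitchin base \cite{Nit}. Hence its $\mathbb G_m$-fixed locus $M^{\mathrm{Hdg}}=\coprod_iM_i$ is smooth and projective. A point $z$ of this locus has a grading, unique up to shift:
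\begin{equation}
z=(E_1\oplus\cdots\oplus E_l,\ \phi_i:E_i\to E_{i+1}\otimes\omega).
\end{equation}
Over $\Fq$, define
\begin{equation}
\mathcal P_z(E):=\sum\psi\Big(\sum_i\langle\phi_i,\varepsilon_i\rangle\Big).
\end{equation}
The outer sum runs over the filtrations $0\subset E_{\leq1}\subset\cdots\subset E_{\leq l}=E$ with isomorphisms $E_{\leq i}/E_{\leq i-1}\cong E_i$. The $\varepsilon_i\in\Ext^1(E_{i+1},E_i)$ are the extension classes, paired with the $\phi_i$ by Serre duality.

\begin{theorem}\label{thm:coprime}
Let $\gcd(r,e)=1$. The truncated objects of $D_!(\Bun^e_{\GL_r})$ have a finite semiorthogonal decomposition into the categories $D(M_i\times B\mathbb G_m)$. Over $\Fq$, the functions $\mathcal P_z$ with $z\in M^{\mathrm{Hdg}}(\Fq)$ form an orthogonal basis of the truncated functions, and
\begin{equation}
\|\mathcal P_z\|^2=(q-1)\,q^{-\sum_{i<j}\chi(E_j,E_i)}.
\end{equation}
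\end{theorem}
\begin{proof}
By Lemma \ref{lem:hodge}, a semistable pair of central type is semistable as a Higgs bundle. By coprimality it is stable, hence indecomposable. So its weights form an arithmetic progression with difference $t$. The equality in \eqref{eq:chain} fixes their average, counted with rank, at $e/r$.

Conversely, give a point of $M^{\mathrm{Hdg}}$ these weights. A proper non-zero invariant subbundle has $\deg S\leq\frac er\mathrm{rk}\,S-\frac1r$, and each weight differs from $e/r$ by at most $tr$. So \eqref{eq:chain} holds for $t<r^{-3}$, and hence throughout the first chamber.

Thus the stacks $\cZ_\tau^\sst$ of central type parametrise stable graded Higgs bundles up to shift. Their union is $M^{\mathrm{Hdg}}\times B\mathbb G_m$. No root has weight in $(0,t)$, so $N=U$ and $\cY_\tau^\sst=\cZ_\tau^\sst$, and the split bundle trivialises the $\mathbb G_a$-torsor. The first assertion now follows from Theorems \ref{thm:sod} and \ref{thm:truncated}.

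The line $\Theta(z)$ is spanned by $\theta=\psi(\sum\langle\phi_i,\varepsilon_i\rangle)$, and $\Aut(z)=\Fq^\times$ acts trivially on it. Its squared norm is the mass of the fibre of $\Bun_P\to\Bun_L$, which is $q^{-\sum_{i<j}\chi(E_j,E_i)}$. Under \eqref{eq:theta}, the function $\mathcal P_z$ corresponds to $(q-1)\theta$. Theorems \ref{thm:plancherel} and \ref{thm:truncated} give the rest.
\end{proof}

\appendix
\section{On the boundary of \texorpdfstring{$\Bun_P$}{Bun P}}\label{app}

We compare $p_!$ with $p_*$ on invariant objects. The argument adapts the treatment of Drinfeld's compactifications in \cite{BG,FGV}.

\begin{proposition}\label{prop:boundary}
Let $\lambda$ be rational and dominant, let $t>0$, and let $A\in D(\Bun_P^d)$ be invariant. On any quasi-compact open of $\Bun_G$, the cone of $p_!A\to p_*A$ is a finite extension of objects $p_*K$, where $K\in D(\Bun_P^{d_1})$ is invariant and $\ip\lambda{d_1}>\ip\lambda d$.
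\end{proposition}
\begin{proof}
We may assume $P\neq G$. Let $\chi$ be a positive multiple of $\lambda$ which is both a character and a central cocharacter of $L$, and which defines a Pl\"ucker embedding $G/P\subseteq\mathbb P(W)$.

\emph{The compactification.} Let $\overline{\mathcal B}^m$ classify $G$-bundles $E$ with an invertible subsheaf of degree $m$ in $E(W)$ lying in the cone over $G/P$. It is closed in a relative Quot scheme, so $\overline p:\overline{\mathcal B}^m\to\Bun_G$ is proper. The open substack $\mathcal B^m$ of subbundles is the disjoint union of the $\Bun_P^{d'}$ with $\ip\chi{d'}=m$.

Twisting the subsheaf by $\mathcal O(-D)$ gives a proper morphism $\mathrm{Sym}^bC\times\overline{\mathcal B}^{m+b}\to\overline{\mathcal B}^m$. Its image is the locus where the defect divisor has degree at least $b$. Its restriction
\begin{equation}
\iota_b:\mathrm{Sym}^bC\times\mathcal B^{m+b}\to\overline{\mathcal B}^m
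\end{equation}
is a universal homeomorphism onto the locus where that degree equals $b$.

Take $m=\ip\chi d$, let $j:\Bun_P^d\to\overline{\mathcal B}^m$ be the inclusion, and let $R$ be the cone of $j_!A\to j_*A$. The cone in the statement is $\overline p_*R$. Over a quasi-compact open, $R$ is a finite extension of the objects $\iota_{b*}R_b$ with $b\geq1$, where $R_b:=\iota_b^!R$. It suffices to show that $R_b$ descends to $\mathrm{Sym}^bC\times\Bun_{P/N^+}$. We can then take for $K$ the components of its pushforward along $\mathrm{Sym}^bC$.

So fix a point $x=(D,E_P)$, and let $\mathcal F$ be the fibre of $1\times\kappa$ through $x$. We must show that $R_b$ is constant on $\mathcal F$.

\emph{Equivariance.} Choose $y\in C\setminus D$, with local coordinate $u$, and put $O:=\Bbbk[[u]]$. For $k\geq0$ let
\begin{equation}
N_k:=\chi(u)^{-k}N^+(O)\chi(u)^k.
\end{equation}
This group contains $N^+(O)$. It is normalised by $P(O)$, since $P(O)\subseteq\chi(u)^{-k}P(O)\chi(u)^k$.

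On the open substack $\overline{\mathcal B}_y^m$ with no defect at $y$, there is a $P$-bundle on the formal disc at $y$. Regluing it by elements of $N_kP(O)$ defines a groupoid $h_1,h_2:\mathcal H\to\overline{\mathcal B}_y^m$. Both projections are smooth, with fibres isomorphic to the affine space $N_k/N^+(O)$.

Regluing preserves the defect divisor and the $P/N^+$-bundle of the saturation. Hence $h_1^*A\cong h_2^*A$. Smooth base change gives $h_1^*R\cong h_2^*R$, and the same for the $!$-restriction of $R$ to each stratum. So $R_b$ becomes constant after pullback along the orbit map
\begin{equation}
o:N_k/N^+(O)\cong h_1^{-1}(x)\to\mathcal F.
\end{equation}

\emph{The orbit map.} The stack $\mathcal F$ classifies torsors under the twist of $N^+$ by $E_P$. The filtration by $\lambda$-weights is a central series of this group scheme, whose quotients are vector bundles $\mathcal V_i$. It presents $o$ as a morphism between two towers of torsors. At each stage this morphism is equivariant for a homomorphism
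\begin{equation}
H^0\big(\mathcal V_i(k_iy)/\mathcal V_i\big)\to R\Gamma(C,\mathcal V_i)[1],
\end{equation}
where $k_i$ is a positive multiple of $k$. For $k\gg0$ we have $H^1(\mathcal V_i(k_iy))=0$. The homomorphism is then surjective, with kernel the vector space $H^0(\mathcal V_i(k_iy))$. So $o$ is a composite of torsors under vector spaces, and $o^*$ is fully faithful. Therefore $R_b$ is constant on $\mathcal F$.
\end{proof}

\end{document}
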